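# Algebraic cycles on abelian varieties with many moduli

Claude

*Autonomous unpublished manuscript*

## Introduction

Let $A$ be a complex abelian variety of dimension $g$, with polarization $\theta$, and let $CH(A)$ be its Chow ring with rational coefficients. Intersections of divisors always provide cycles on $A$. Jacobians carry more. Beauville [B2] described the ring generated by the subvarieties $W_d$ modulo algebraic equivalence, and by Ceresa's theorem [C] this ring is in general larger than $\mathbf Q[\theta]$ already in codimension 2. How special must an abelian variety be to carry such extra cycles? We show that, at the level of cycle classes, a count of moduli suffices to exclude them.

Let $f:\mathcal A\to B$ be a polarized abelian scheme of relative dimension $g$ over a smooth irreducible quasi-projective complex variety. *We assume throughout that its monodromy is Zariski dense in $\mathrm{Sp}_{2g}$.* Let $D$ be its number of moduli, that is, the dimension of the image of $B$ in the moduli space. A partition $\lambda=(\lambda_1\ge\dots\ge\lambda_g\ge 0)$ defines an irreducible local system $\mathbf V_\lambda$ on $B$. For $1\le w\le g$ put
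$$D_w=g+(g-1)+\dots+(g-w+1).$$

Call a cycle of codimension $p$ on $A$ *$\ell$-adically trivial* if its class in Jannsen's group $H^{2p}_{\rm cont}(A_K,\mathbf Q_\ell(p))$ vanishes for some finitely generated field of definition $K$ [J1]. This class contains the cohomology class, the $\ell$-adic Abel–Jacobi invariant and all their higher analogues. It is expected to vanish only for the zero class [J2].

**Theorem.** a) *Assume $2p\le g$ and $D\ge (p+1)g-\binom p2-1$. On a very general fibre of $f$, every cycle of codimension $p$ is the sum of a polynomial in divisor classes and an $\ell$-adically trivial cycle.*

b) *There is a dense Zariski open subset $B^\circ\subset B$ such that, for every smooth morphism $U\to B^\circ$, every $\lambda$ and every $w$, one has $H^j(U,\mathbf V_\lambda)=0$ whenever*
$$j\le\min(g-w,\;D-D_w)\quad\text{and}\quad j<\lambda_1+\dots+\lambda_w-\lambda_{w+1}-\dots-\lambda_g .$$

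The moduli space has dimension $g(g+1)/2$, while for fixed $p$ the bound in a) is linear in $g$. For $p=2$ it reads $D\ge 3g-2$, and Jacobians show that this is optimal. If the expectation recalled above holds, then a) says that $CH^p(A)$ is spanned by products of divisors, and so reduces to $\mathbf Q\theta^p$ modulo algebraic equivalence. That last statement remains conditional. The Theorem itself is unconditional.

Part b) is a connectivity theorem in the sense of Nori [N]. The earlier results for abelian varieties that we know concern homogeneous families. The full moduli space was studied by Nori (see [H], §14, for normal functions) and by Fakhruddin [F], and normal functions on other Shimura varieties by Keast and Kerr [KK]. In those cases the tangent space of the base is the nilradical of a parabolic subalgebra, so Kostant's theorem is available. For an arbitrary family the tangent space is unknown.

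We get around this in two steps, after fixing notation in §1. In §2 the Ax–Schanuel theorem [MPT], [BCFN] puts the tangent space in general position. That theorem was applied earlier to ranks of Kodaira–Spencer and Betti maps [ACZ], [G], and to squares of divisors [V]. In §3 we show that this general position suffices to transfer Kostant's vanishing to the family. We use Bott's theorem on a Grassmannian, in the spirit of the vanishing theorem for Koszul modules [AFPRW]. The Theorem follows in §4 by Nori's method, and §5 discusses the bounds.

## 1. Families of abelian varieties

**(1.1)** Let $\mathbf H=R^1f_*\mathbf Q$. We realize $\mathbf V_\lambda$ in the traceless tensors of $\mathbf H^{\otimes|\lambda|}$, so that it is a variation of Hodge structure of weight $|\lambda|$.

Fix $b\in B$. Write $H=H^1(\mathcal A_b,\mathbf C)=V\oplus V^*$, where $V=H^{1,0}$. Let $M=\bigoplus_a M_a$ be the complex fibre of $\mathbf V_\lambda$, where $M_a$ has Hodge type $(a,|\lambda|-a)$. Thus $M_0$ is the Schur module $S_\lambda V^*$.

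**(1.2)** The abelian subalgebra $\mathfrak u=S^2V^*$ of $\mathfrak{sp}(H)$ maps $V$ to $V^*$, hence $M_a$ to $M_{a-1}$. For a subspace $T\subset\mathfrak u$ we denote by $H^j(T,M)_a$ the cohomology of
$$\wedge^{j-1}T^*\otimes M_{a+1}\longrightarrow\wedge^{j}T^*\otimes M_{a}\longrightarrow\wedge^{j+1}T^*\otimes M_{a-1}.$$
We write $T_b\subset\mathfrak u$ for the image of the Kodaira–Spencer map $\kappa$ at $b$. It has dimension $D$ for $b$ general.

**(1.3)** Let $A$ be a complex abelian variety. By [B1], $CH^q(A)$ is the direct sum of the subspaces $CH^q_{(s)}(A)$ on which $n^*$ acts as $n^{2q-s}$. These vanish for $s>q$, and $CH^q_{(q)}(A)$ is spanned by products of $q$ elements of $\mathrm{Pic}^0(A)$.

We also use Künnemann's Lefschetz decomposition [K], valid for a polarized abelian scheme over a smooth quasi-projective variety $U$ over a field. Take $\theta$ symmetric and trivial along the zero section. There are relative Chow projectors $\pi_i$, for $0\le i\le g$, such that every cycle of codimension $p$ is a sum of terms
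$$\theta^{p-q}\,y,\qquad y\in CH^q,\quad \pi_i y=y,\quad q\le p .$$
On the higher direct images, $\pi_i$ cuts out the primitive part $\mathbf V_{(1^i)}$ of $R^if_*\mathbf Q$. On each fibre, such a $y$ lies in $CH^q_{(2q-i)}$.

## 2. The tangent space at a general point

**(2.1)** Let $W\subset V$ have dimension $w$. The subspace $W\cdot V\subset S^2V$ has dimension $D_w$. For $T\subset S^2V^*$, put
$$\Sigma_w(T)=\{\,W\in\mathrm{Gr}(w,V)\ :\ T\to(W\cdot V)^*\ \text{is not surjective}\,\}.$$

**Proposition 2.2.** *There is a dense open subset $B^\circ\subset B$ such that, for $b\in B^\circ$ and every $w$ with $D_w\le D$, the locus $\Sigma_w(T_b)$ has codimension $>D-D_w$ in $\mathrm{Gr}(w,V)$.*

**(2.3)** The assertion concerns only the subspaces $T_b$ for general $b$. We may therefore add a level structure, and then replace $B$ by a smooth dense open subset of its image in the fine moduli space. The monodromy remains dense, and now $\dim B=D$.

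Let $G=\mathrm{Sp}_{2g}$, and let $P\to B$ be the algebraic principal $G$-bundle of symplectic isomorphisms $\phi:\mathbf C^{2g}\to H^1_{\rm dR}(\mathcal A_b)$. The Gauss–Manin connection $\nabla$ gives a flat connection on $P$, with connection form $\omega:T_P\to\mathfrak g$. It has regular singularities, so its Galois group is the Zariski closure $G$ of the monodromy.

We use the Ax–Schanuel theorem in the following form ([BCFN], Theorem A). *Let $Z\subset P$ be an irreducible algebraic subvariety, and $L\subset Z$ an irreducible analytic germ contained in a horizontal leaf. If $\dim Z<\dim L+\dim G$, the projection of $L$ lies in an irreducible subvariety of $B$ on which the monodromy is not Zariski dense in $G$.*

**Lemma 2.4.** *Let $Z\subset P$ be an irreducible subvariety dominating $B$, with $\dim Z\ge\dim G$. Then $\omega:T_zZ\to\mathfrak g$ is surjective for $z$ general in $Z$.*

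*Proof.* Suppose that $\omega|_Z$ has generic rank $\rho<\dim G$. Choose a smooth point $z$ of $Z$ where the rank is $\rho$, lying over a very general point $b\in B$. The Mumford–Tate group at $b$ is then $\mathrm{GSp}_{2g}$.

In a flat local trivialization of $P$, the horizontal leaves are the fibres of the projection to $G$. By the constant rank theorem, the leaf through $z$ meets $Z$ in a germ $L$ of dimension $\dim Z-\rho$. Thus $\dim L>0$ and $\dim Z<\dim L+\dim G$.

Since $L$ is horizontal, its projection has positive dimension. By (2.3), the point $b$ lies on an irreducible subvariety $Y\subset B$ of positive dimension on which the monodromy is not dense.

The generic Mumford–Tate group on $Y$ contains that of $b$, so it is $\mathrm{GSp}_{2g}$. By André's theorem [A], the connected algebraic monodromy group of a resolution of $Y$ is normal in $G$. Being a proper subgroup, it is trivial. The theorem of the fixed part now shows that the family is isotrivial over $Y$. This is impossible, because $B$ is embedded in the moduli space. ∎

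*Proof of the Proposition.* Let $\mathcal G\to B$ be the bundle of $w$-planes in the Hodge bundle. After shrinking $B$, the loci $\Sigma_w(T_b)$ form a closed subset of $\mathcal G$. Let $\Sigma$ be a component of this subset which dominates $B$, and let $c$ be its codimension. It suffices to prove that $c>D-D_w$.

Fix an isotropic $w$-plane $W_0\subset\mathbf C^{2g}$, with stabilizer $G_0\subset G$. Put
$$Z=\{\,(b,\phi)\in P\ :\ (b,\phi(W_0))\in\Sigma\,\}.$$
This is a principal $G_0$-bundle over $\Sigma$, hence is irreducible. We have $\dim G/G_0=w(g-w)+D_w$ and $\dim\mathcal G=D+w(g-w)$. Therefore
$$\dim Z=\dim G+D-D_w-c .$$

Suppose that $c\le D-D_w$. By the Lemma, $\omega$ is surjective on $T_zZ$ for some $z=(b,\phi)$. Put $W=\phi(W_0)$, and identify $\mathfrak g$ with $\mathfrak{sp}(H)$ through $\phi$. For $\xi\in T_zZ$, the endomorphism $\omega(\xi)$ sends $\phi(x)$ to $\nabla_\xi\,\phi(x)$.

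For $x\in W_0$, the section $\phi(x)$ stays in the Hodge bundle along $Z$. So if $\xi$ lies over the tangent vector $t$ to $B$, then
$$\langle\omega(\xi)v,v'\rangle=\langle\kappa(t)v,v'\rangle\qquad\text{for } v\in W,\ v'\in V .$$
The restriction map $\mathfrak{sp}(H)=S^2H^*\to(W\cdot V)^*$ is surjective. Hence so is $T_b\to(W\cdot V)^*$, which contradicts $(b,W)\in\Sigma$. ∎

## 3. Koszul cohomology

This section is linear algebra. We fix $w$, and write $\mathrm{Gr}=\mathrm{Gr}(w,V)$. The letter $W$ also denotes the tautological subbundle on $\mathrm{Gr}$, and we put $\mathcal E=S^2(V/W)$.

**Proposition 3.1.** *Let $T\subset S^2V^*$, and let $0\le j\le g-w$. Assume that $\Sigma_w(T)$ has codimension $>j$. If $\lambda$ has at most $w$ nonzero parts, then $H^j(T,M)_a=0$ for all $a\ge1$.*

**(3.2)** We first describe the cohomology of the whole algebra $\mathfrak u$. Put
$$N^r=H^0(\mathrm{Gr},\ \wedge^r\mathcal E\otimes S_\lambda W^*).$$
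The surjections $S^2V\to\mathcal E$ and $V^*\to W^*$ give a map $\wedge^r(S^2V)\otimes M_0\to N^r$.

This map kills coboundaries. Indeed, the differential replaces a tensor factor $v\in V$ by $\sum_i ve_i\otimes e_i^*$, where $(e_i)$ is any basis of $V$. Take a basis whose first $w$ vectors span $W$. Then $ve_i$ vanishes in $\mathcal E$ for $i\le w$, and $e_i^*$ vanishes in $W^*$ for $i>w$. We thus obtain maps
$$\varepsilon_r:H^r(\mathfrak u,M)_0\longrightarrow N^r ,$$
which are compatible with exterior multiplication by $S^2V$.

**Lemma 3.3.** *The bundles $\wedge^r\mathcal E\otimes S_\lambda W^*$ have no higher cohomology. For $r\le g-w$ we have $H^r(\mathfrak u,M)=H^r(\mathfrak u,M)_0$, and $\varepsilon_r$ is bijective.*

*Proof.* We write weights for $\mathrm{GL}(V^*)$, and put $\rho=(g,\dots,1)$. By Kostant's theorem [Ko], $H^r(\mathfrak u,M)$ has one irreducible summand for each subset $S\subset\{1,\dots,g\}$ with $\sum_{i\in S}(g+1-i)=r$. To get its highest weight, change the signs of the coordinates of $\lambda+\rho$ indexed by $S$, arrange the result in decreasing order, and subtract $\rho$.

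The same theorem, in rank $g-w$ with trivial coefficients, decomposes $\wedge^r\mathcal E$. It is the sum of the bundles $S_{\nu(S)}(V/W)^*$, for those $S$ contained in $\{w+1,\dots,g\}$. The weights $\nu(S)$ are distinct, and have nonpositive entries with sum $-2r$.

Each weight $(\lambda_1,\dots,\lambda_w,\nu(S))$ is therefore dominant. By Bott's theorem [Bo] there is no higher cohomology, and $N^r$ is the sum of the irreducible modules with these highest weights. The image of $\varepsilon_r$ generates the bundle, so it has a nonzero projection to each summand. As the summands are pairwise non-isomorphic, $\varepsilon_r$ is surjective.

Now let $r\le g-w$. Then every $S$ occurring in Kostant's theorem is contained in $\{w+1,\dots,g\}$. Since $\lambda_i=0$ for $i>w$, the corresponding highest weight is $(\lambda_1,\dots,\lambda_w,\nu(S))$. So the whole of $H^r(\mathfrak u,M)$ has the same dimension as $N^r$. Together with the surjectivity of $\varepsilon_r$, this proves both remaining assertions. ∎

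*Proof of the Proposition.* Let $I\subset S^2V$ be the annihilator of $T$, and put $n=j+a$. For each $m$ we have the Koszul resolution
$$0\to S^mI\to S^{m-1}I\otimes S^2V\to\dots\to\wedge^m(S^2V)\to\wedge^mT^*\to0 .$$
Consequently $H^j(T,M)_a$ is the cohomology in degree $j$ of the complex
$$C^r=\bigoplus_{u+a'=n-r}S^uI\otimes\wedge^r(S^2V)\otimes M_{a'} .$$
Its differential is the sum of the differential of the resolution, which lowers $u$, and the differential of $\mathfrak u$-cohomology, which lowers $a'$.

Filter $C^\bullet$ by $u$. The first page of the spectral sequence consists of the spaces $S^uI\otimes H^r(\mathfrak u,M)_{a'}$. By the Lemma, only $a'=0$ contributes in degree $j$. Hence $H^j(C^\bullet)$ is a subquotient of the cohomology in degree $j$ of
$$S^{n-\bullet}I\otimes H^\bullet(\mathfrak u,M)_0 .$$
This complex maps to $S^{n-\bullet}I\otimes N^\bullet$, bijectively in degrees $\le j$. It is thus enough to prove that the latter complex is exact in degree $j$.

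That complex is obtained by taking global sections of
$$\mathcal K^r=S^{n-r}I\otimes\wedge^r\mathcal E\otimes S_\lambda W^*\qquad(0\le r\le n),$$
the twisted Koszul complex of the map $I\otimes\mathcal O\to\mathcal E$. At a point $W$ this map has kernel $I\cap W\cdot V$, so it is injective outside $\Sigma=\Sigma_w(T)$. Outside $\Sigma$, the complex $\mathcal K^\bullet$ is therefore exact in degrees $<n$. This includes all degrees $\le j$, because $a\ge1$.

We claim that $\mathcal K^\bullet$ is exact in degrees $\le j$ everywhere. Otherwise let $\mathcal H^r$, with $r\le j$, be its first nonzero cohomology sheaf. Being supported on $\Sigma$, it equals the local hypercohomology sheaf $\mathcal H^r_\Sigma(\mathcal K^\bullet)$. But $\mathcal K^\bullet$ consists of vector bundles in nonnegative degrees on a smooth variety. So this sheaf vanishes for $r<\operatorname{codim}\Sigma$, a contradiction.

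Thus $0\to\mathcal K^0\to\dots\to\mathcal K^{j+1}$ is exact. By the Lemma its terms have no higher cohomology, so it remains exact on global sections. ∎

**Corollary 3.4.** *Keep the hypotheses on $T$ and $j$, let $\lambda$ be arbitrary, and put $e=\lambda_{w+1}+\dots+\lambda_g$. Then $H^j(T,M)_a=0$ for $a>e$.*

*Proof.* Let $M'$ be the module attached to $(\lambda_1,\dots,\lambda_w)$. By Pieri's rule, $M$ is a direct summand of $M'\otimes H^{\otimes e}$, compatibly with Hodge types. The $T$-module $H^{\otimes e}$ has a filtration whose quotients are its Hodge components, with trivial action. Their types $(c,e-c)$ satisfy $0\le c\le e$. It remains to apply the Proposition to $M'$. ∎

## 4. Proof of the main result

Let $B^\circ$ be as in Proposition 2.2, and let $U\to B^\circ$ be smooth. The group $H^j(U,\mathbf V_\lambda)$ carries a mixed Hodge structure, with weights $\ge j+|\lambda|$ [S].

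**Proposition 4.1.** *Let $j\le\min(g-w,\,D-D_w)$, and put $e=\lambda_{w+1}+\dots+\lambda_g$. Then $F^{j+e+1}H^j(U,\mathbf V_\lambda)=0$.*

*Proof.* Let $\mathrm{DR}=\Omega_U^\bullet\otimes\mathcal V_\lambda$ be the algebraic de Rham complex of $\mathbf V_\lambda$, with its Hodge filtration. The Hodge filtration on cohomology is defined by the logarithmic de Rham complex on a compactification. Restricting to $U$, we see that $F^nH^j(U,\mathbf V_\lambda)$ lies in the image of $\mathbb H^j(U,F^n\mathrm{DR})$. So it suffices to show that $\mathrm{gr}^n_F\mathrm{DR}$ is exact in degrees $\le j$ for all $n>j+e$.

This is a complex of vector bundles with $\mathcal O_U$-linear maps, so we may check exactness on fibres. Let $x\in U$ lie over $b$, and let $R$ be the kernel of the surjection $T_xU\to T_b$. The fibre at $x$ has, in degree $i$, the cohomology
$$\bigoplus_{r\le i}\wedge^{i-r}R^*\otimes H^r(T_b,M)_{n-i}.$$
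For $i\le j$ we have $n-i>e$. By Proposition 2.2 and Corollary 3.4, every summand vanishes. ∎

**(4.2)** A nonzero rational mixed Hodge structure with weights $\ge m$ has $F^{\lceil m/2\rceil}\ne0$, by Hodge symmetry. If $j<|\lambda|-2e$, then $j+e+1\le\lceil(j+|\lambda|)/2\rceil$. The Proposition then forces $H^j(U,\mathbf V_\lambda)=0$. This proves part b) of the Theorem.

**Corollary 4.3.** *Under the hypotheses of* a), *we have $H^j(U,\mathbf V_\lambda)=0$ whenever $j<|\lambda|$ and $j+|\lambda|\le2p$.*

*Proof.* Take $w=p+1$. We have $j\le p-1$, and the hypotheses of a) say exactly that $p-1\le\min(g-w,\,D-D_w)$. If $e=0$, then $j<|\lambda|=|\lambda|-2e$. If $e>0$, then $|\lambda|-e\ge p+1$, so that $|\lambda|-2e\ge2p+2-|\lambda|>j$. In both cases part b) applies. ∎

**(4.4)** We now prove a). Choose a finitely generated field $k_0\subset\mathbf C$ over which $f$, $\theta$ and $B^\circ$ are defined. Let $A$ be the fibre over a point $b\in B(\mathbf C)$ which is generic over $k_0$.

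A cycle $z\in CH^p(A)$ is defined over a finitely generated extension $K$ of $k_0(b)$. Let $k$ be the algebraic closure of $k_0$ in $K$. Then $K$ is the function field of a geometrically irreducible $k$-variety $U$, which we may take quasi-projective and smooth over $B^\circ_k$. The cycle $z$ spreads out to $\mathcal A_U$.

By (1.3) it suffices to treat a cycle $y\in CH^q(\mathcal A_U)$ with $q\le p$ and $\pi_iy=y$. Put $s=2q-i$. If $s\ge q$, the restriction of $y$ to $A$ is a polynomial in divisor classes, again by (1.3).

Suppose that $s<q$, so that $s<i$. For $m\le2q$, the image of $\pi_i$ on $H^m(\mathcal A_{U_{\bar k}},\mathbf Q_\ell)$ is
$$H^{m-i}(U_{\bar k},\ \mathbf V_{(1^i)}\otimes\mathbf Q_\ell).$$
Here $m-i\le s<i$ and $m\le2p$. So this group vanishes, by Corollary 4.3 and comparison with singular cohomology.

The projector $\pi_i$ acts on the Hochschild–Serre spectral sequence [J1]
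$$H^r_{\rm cont}\bigl(k,H^m(\mathcal A_{U_{\bar k}},\mathbf Q_\ell(q))\bigr)\ \Longrightarrow\ H^{r+m}_{\rm cont}(\mathcal A_U,\mathbf Q_\ell(q)).$$
It kills every term of total degree $2q$. Being idempotent, it kills $H^{2q}_{\rm cont}(\mathcal A_U,\mathbf Q_\ell(q))$. Hence the class of $y=\pi_iy$ is zero, and so is the class of $\theta^{p-q}y$ on the generic fibre $A_K$. ∎

## 5. Examples and limits

For the classical Abel–Jacobi map only $H^1$ is involved, and fewer moduli are needed.

**Corollary 5.1.** *Assume $2\le p\le g-2$ and $D>D_{p+1}$. On a very general fibre $A$, the Abel–Jacobi image of $CH^p(A)_{\rm hom}$ is that of $\theta^{p-1}\cdot\mathrm{Pic}^0(A)_{\mathbf Q}$.*

*Proof.* The action of $n^*$ shows that only $CH^p_{(1)}(A)$ contributes. As in (4.4), we are reduced to cycles $\theta^{p-q}y$ with $\pi_{2q-1}y=y$. The case $q=1$ gives $\theta^{p-1}\cdot\mathrm{Pic}^0(A)_{\mathbf Q}$.

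For $q\ge2$, part b) with $w=q+1$ shows that $H^0$ and $H^1$ of $\mathbf V_{(1^{2q-1})}$ vanish on $U$. The normal function of $y$ thus has zero cohomology class and no fixed part, so it is zero with rational coefficients. ∎

**(5.2)** Let $g\ge4$. Part a) applies with $p=2$ to every irreducible subvariety of the moduli space which strictly contains the Jacobian locus. For $g\ge5$ it applies to Prym varieties, which have $3g$ moduli.

It fails for Jacobians themselves, where $D=3g-3=D_3$. The Ceresa cycle has a nonzero class in $H^1(U,\mathbf V_{(1,1,1)})$ for every $U$ dominating $\mathcal M_g$, given by the Johnson homomorphism (see [H]). Its Fourier transform in codimension 2 is a multiple of the class $N^2(w)$ of [B2]. It therefore has a primitive component which is not $\ell$-adically trivial, whereas polynomials in divisors have no such component.

So the inequality $j\le D-D_w$ in b) cannot be weakened for $w=3$. The same holds for $w=2$. Hyperelliptic Jacobians have $2g-1=D_2$ moduli, and Collino's higher cycle [Co] gives a nonzero class in $H^1(U,\mathbf V_{(1,1)})$.

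**(5.3)** We do not know whether the bound in a) is optimal for $p\ge3$. In particular it remains to decide whether, for fixed $p$ and large $g$, the number of moduli needed must grow like $pg$, or whether $Cg$ moduli suffice for an absolute constant $C$.
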